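\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{statement}{Proposition}
\newtheorem{problem}{Problem}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\sgn{\operatorname{sgn}}

\title{The problem of describing phase diagrams of spin systems with finite-range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the ways in which the simplex of equilibrium states can depend on the temperature for classical and quantum spin systems on $\Z^d$, $d\ge2$, with a bounded finite-range interaction, not assumed translation invariant. A proper simplex bundle occurs if and only if its fibers are nonempty and are single points at high temperature. Up to a change of the temperature scale, each such bundle is obtained from the planar Ising ferromagnet by modifying its couplings and fields on a set of density zero. In one example, every metrizable Choquet simplex appears in every interval of low temperatures.
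\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to find out what restrictions the locality of an interaction imposes on its phase diagram. At each inverse temperature $\beta$ the equilibrium states of a spin system form a Choquet simplex, whose extreme points are the pure phases. By the phase diagram we mean the whole family of these simplices, with its topology and affine structure. For the Ising ferromagnet on $\Z^2$ it is very simple: by the theorem of Aizenman and Higuchi \cite{A,H}, the simplex is a point for $0\le\beta\le\beta_c$ and a segment for $\beta>\beta_c$. Somewhat richer behavior is known in other local models. There is a continuum of pure states on a half-plane \cite{ANS}, and on specially chosen graphs uniqueness can depend nonmonotonically on the parameter \cite{BHW}.

Without locality the picture is quite different. Israel and Phelps \cite{IP} showed that the invariant equilibrium states of a long-range interaction can form very general simplices. Bratteli, Elliott, Herman and Kishimoto \cite{BEH,BEK} constructed flows on simple $C^*$-algebras whose simplices of KMS states vary almost arbitrarily with $\beta$. Thomsen \cite{Th} obtained pairwise nonisomorphic simplices on the CAR algebra, which is the algebra of observables of a spin system. Finally, Elliott and Thomsen \cite{ET} characterized the possible families abstractly, as the \emph{proper simplex bundles}, and realized on the CAR algebra every such bundle with one point over $\beta=0$; see also \cite{ES}. These flows are built from Bratteli diagrams or from classification theorems, and the constructions give no local Hamiltonian. Thomsen remarks that his examples have ``presumably no physical significance.'' This leaves the question of which bundles come from finite-range interactions. To our knowledge, it was not known even whether every individual simplex does.

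We show that only the two classical restrictions remain: \emph{equilibrium states exist at all temperatures, and they are unique at high temperature}. Moreover, it is enough to use nearest-neighbor Ising models on $\Z^2$ with couplings $0,\pm1$ and fields $0,1$. These models are not translation invariant, and we do not settle the translation invariant version of the problem.

The difficulty is that a spin with a bounded interaction always fluctuates, whereas a prescribed simplex requires constraints of unbounded precision, and these must work at all temperatures at once. We replace single spins by large ferromagnetic rectangles joined by a few bonds. Widely separated spins on the boundary of a rectangle behave like independent noisy copies of one sign. These signs obey a new Ising model, whose couplings are arbitrary integer multiples of one increasing function of the inverse temperature. Such a model can approximate any transition matrix that depends continuously on $\beta$.

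Several ingredients have precedents. Approximate intertwining of projective limits was applied to KMS states in \cite{Th}. The encoding of logical constraints in planar Ising models with fields is familiar from complexity theory \cite{Ba} and from the universality theorem of De las Cuevas and Cubitt \cite{DC}, which concerns finite systems and allows arbitrarily large couplings. Our wires imitate the Ising chain with growing couplings \cite[Section~6.1]{G}.

Section~2 contains the definitions, the statement of the problem, and a presentation of an arbitrary bundle by stochastic matrices. In Section~3 we study large rectangles and the networks made of them. The main theorem and the resulting classification are proved in Section~4. Section~5 gives examples.

\section{Basic notions}

\subsection{Gibbs measures and simplex bundles}

An Ising model on $\Z^2$ is given by a formal Hamiltonian
\begin{equation}\label{ham}
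H(\sigma)=-\sum_{x\sim y}J_{xy}\sigma_x\sigma_y-\sum_xh_x\sigma_x,\qquad \sigma_x=\pm1,
\end{equation}
where the first sum is over nearest-neighbor bonds. A Gibbs measure at $\beta\in\R$ is a probability measure whose conditional distributions in finite volumes are proportional to $e^{-\beta H}$. These measures form a nonempty metrizable Choquet simplex ${\cal G}_\beta$; see \cite{G}. The \emph{ferromagnet} is the model with $J\equiv1$ and $h\equiv0$. Its critical point is $\beta_c=\frac12\log(1+\sqrt2)$.

\begin{definition}[\cite{ET}]
A proper simplex bundle is a second countable locally compact Hausdorff space $S$ with a proper continuous map $\pi\colon S\to\R$ such that the fibers are Choquet simplices and the continuous fiberwise affine functions separate the points of $S$. An isomorphism of bundles is a fiberwise affine homeomorphism commuting with the projections.
\end{definition}

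The set of pairs $(\beta,\mu)$ with $\mu\in{\cal G}_\beta$, in the weak topology, is a proper simplex bundle. We call it the \emph{Gibbs bundle}. The KMS states of a quantum spin system form in the same way its \emph{KMS bundle}, the fiber over $0$ consisting of the trace.

\subsection{Setting of the problem}

A \emph{finite-range system} on $\Z^d$ is a classical or quantum spin system with a fixed finite (respectively, finite-dimensional) single-site space, whose interaction terms have uniformly bounded norms and supports of uniformly bounded diameter.

\begin{problem}
Describe, up to isomorphism, the Gibbs bundles and the KMS bundles of finite-range systems on $\Z^d$.
\end{problem}

For $d=1$ the equilibrium state is always unique \cite{G,BR}, so the problem concerns $d\ge2$.

\subsection{Projective limits depending on a parameter}

Let $\Delta(V)$ be the simplex of probability vectors on a finite set $V$, with the $\ell^1$ norm. A \emph{kernel} from $V$ to $U$ is a stochastic matrix $P(v,u)$. It acts as a contraction $\mu\mapsto\mu P$ from $\Delta(V)$ to $\Delta(U)$. The norm of a matrix is the largest $\ell^1$ norm of its rows.

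A \emph{projective system} over $T\subset\R$ consists of finite sets $V_n$ and kernels $P_n(\beta)$ from $V_{n+1}$ to $V_n$, continuous in $\beta\in T$. Its limit is
$$
\varprojlim P_n=\{(\beta,(\mu_n)):\ \beta\in T,\ \mu_n\in\Delta(V_n),\ \mu_{n+1}P_n(\beta)=\mu_n\}.
$$
A projective limit of simplices is a simplex, so for $T=\R$ this is a proper simplex bundle with nonempty fibers. The limit does not change if we pass to a subsequence of levels and compose the kernels. Nor does it change if we \emph{pad} the sets $V_n$ by new states, giving them zero columns and arbitrary rows supported on the old states.

We will use the following standard form of approximate intertwining.

\begin{lemma}\label{pert}
Let $(V_n,P_n)$ and $(V_n,Q_n)$ be projective systems over $T$. If the series $\sum_n\|P_n-Q_n\|$ converges uniformly on compact subsets of $T$, then their limits are isomorphic.
\end{lemma}

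\begin{proof}
Send $(\mu_n)$ to $(\nu_n)$, where $\nu_n=\lim_k\mu_kQ_{k-1}\cdots Q_n$. Consecutive terms differ by at most $\|P_k-Q_k\|$. Hence the map is well defined, continuous and fiberwise affine, and $\|\nu_n-\mu_n\|\to0$. Define a map in the opposite direction in the same way. The composition sends $(\mu_n)$ to a point $(\mu_n')$ of the same limit with $\|\mu_n-\mu_n'\|\to0$. These distances are nondecreasing in $n$, so they vanish. The same applies to the other composition.
\end{proof}

By a theorem of Lazar and Lindenstrauss \cite{LL}, every metrizable Choquet simplex $\Sigma$ is a projective limit of finite-dimensional simplices with surjective affine maps. Take the barycentric coordinates at a high level, together with preimages of its vertices. This gives the following property:

\smallskip
(LL) \emph{For every continuous affine $F\colon\Sigma\to\R^k$ and every $\epsilon>0$, there are finitely many points $s_i\in\Sigma$ and continuous affine functions $a_i\ge0$ with $\sum a_i=1$ and $\|F-\sum a_iF(s_i)\|<\epsilon$ on $\Sigma$.}
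\smallskip

We need a version of their theorem for bundles.

\begin{statement}\label{pres}
Every proper simplex bundle with nonempty fibers is isomorphic to the limit of a projective system over $\R$. One may assume that $V_n=\{\pm1\}^{r_n}$, $r_n\ge1$, and that all entries of all the kernels are positive.
\end{statement}

\begin{proof}
Add one-point fibers over $\pm\infty$, so that $S$ becomes a compact metrizable space over $[-\infty,\infty]$, and fix a metric on this interval. The space $A$ of continuous fiberwise affine functions still separates points, since we may multiply by compactly supported functions of $\pi$. Choose a separating sequence $f_k\in A$ with $|f_k|\le1$. The restrictions of $A$ to a fiber contain the constants and separate points. They are therefore uniformly dense among the continuous affine functions on the fiber.

We construct kernels $P_n$ and maps $e^n\colon S\to\Delta(V_n)$ with coordinates in $A$, starting from a one-point set $V_0$. Suppose that $e^n$ and $P_0,\dots,P_{n-1}$ are defined. Choose $0<\delta_n<2^{-n}$ such that each product $P_{n-1}\cdots P_k$ changes by at most $2^{-n}$ when $\beta$ moves by at most $\delta_n$.

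Apply (LL) in one fiber to $F=(e^n,f_1,\dots,f_n)$ with $\epsilon=2^{-n}$. After a small perturbation, the $a_i$ belong to $A$, have sum $1$, and are strictly positive on this fiber. By compactness, positivity and the inequality in (LL) persist over a neighborhood of its base point, which we take of diameter less than $\delta_n$.

Cover the interval by finitely many such neighborhoods $U_j$, with functions $a_{ji}$ and points $s_{ji}$. Take a partition of unity $\chi_j$ with $\operatorname{supp}\chi_j\subset U_j$. Take also continuous functions $0\le\psi_j\le1$ supported in $U_j$ and equal to $1$ on $\operatorname{supp}\chi_j$. Let $V_{n+1}$ be the set of pairs $(j,i)$, and put
\begin{align*}
e^{n+1}_{ji}&=(\chi_j\circ\pi)\,a_{ji},\\
P_n(\beta)((j,i),\cdot)&=\psi_j(\beta)e^n(s_{ji})+(1-\psi_j(\beta))\sum_l\chi_l(\beta)e^n(s_{l1}).
\end{align*}
Then:
\begin{itemize}
\item[(a)] $\|e^{n+1}(s)P_n(\pi s)-e^n(s)\|\le2^{-n}$;
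\item[(b)] $|f_k(s)-\sum_{v\in V_{n+1}}e_v^{n+1}(s)f_k(s_v)|\le2^{-n}$ for $k\le n$;
\item[(c)] every row of $P_n(\beta)$ is a convex combination of vectors $e^n(s)$ with $\pi s$ within $\delta_n$ of $\beta$.
\end{itemize}
By (a), the limits $\Phi_k(s)=\lim_ne^n(s)(P_{n-1}\cdots P_k)(\pi s)$ are uniform, and $\|\Phi_n-e^n\|\le2^{1-n}$. They define a continuous fiberwise affine map $\Phi\colon S\to\varprojlim P_n$. By (b), $\Phi(s)$ determines all the values $f_k(s)$, so $\Phi$ is injective.

Let $(\beta,(\mu_n))$ be a point of the limit. By (c), $\mu_n=\int e^n\,d\lambda_n$ for a probability measure $\lambda_n$ lying over the $\delta_n$-neighborhood of $\beta$. The choice of $\delta_n$ gives $\|\mu_k-\int\Phi_k\,d\lambda_n\|\le3\cdot2^{-n}$ for $n>k$. A weak limit point of the $\lambda_n$ is carried by the fiber over $\beta$, and its barycenter $s$ satisfies $\Phi_k(s)=\mu_k$ for all $k$. Thus $\Phi$ is a continuous bijection of compact spaces, and we restrict it over $\R$.

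Finally, pad the sets $V_n$ to cubes, and mix $P_n$ with the uniform kernel, the latter taken with weight $2^{-n}$. By Lemma~\ref{pert} the limit is unchanged.
\end{proof}

\section{Block spins and planar networks}

\subsection{Boundary spins of a large rectangle}

Let $R\subset\Z^2$ be a rectangle with both sides between $\ell$ and $\ell^2$. A set $X$ of its boundary vertices is a set of \emph{ports} if they are at distance at least $\sqrt\ell$ from one another and from the corners. Distances are taken in the maximum norm.

\begin{statement}\label{block}
There is a function $m\colon[0,\infty)\to[0,1)$ with the following properties. It vanishes on $[0,\beta_c]$ and is positive, continuous and nondecreasing on $(\beta_c,\infty)$. Let $I$ be either $[0,\beta_c]$ or a compact subset of $(\beta_c,\infty)$. Then there are $c,C>0$ such that, for $b\in I$, large $\ell$, and any set $X$ of $k\ge1$ ports, the ferromagnet on $R$ with free boundary condition and inverse temperature $b$ satisfies
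\begin{equation}\label{ports}
\left|\frac{\operatorname{Prob}(\sigma|_X=\xi)}{\nu(\xi)}-1\right|\le C^k\ell^{-c},\qquad
\nu(\xi)=\frac12\sum_{s=\pm1}\prod_{x\in X}\frac{1+m(b)s\xi_x}{2},
\end{equation}
for all $\xi\in\{\pm1\}^X$.
\end{statement}

\begin{proof}
Let $\phi$ be the free random-cluster measure on $R$ with $q=2$ and $p=1-e^{-2b}$. The spins are obtained by giving its clusters independent fair signs. We use the FKG inequality, the domain Markov and finite energy properties, and monotonicity in $p$ and in the boundary condition \cite{Gr}.

We also use two known bounds on the probability that the center of a wired box of radius $n$ is connected to its boundary. It is at most $Cn^{-c}$ at the critical point \cite{DHN}, and at most $e^{-cn}$ at each subcritical parameter \cite{DRT}.

Once $m$ is bounded away from $1$ on $I$, we have $\nu(\xi)\ge C^{-k}$. So it suffices to bound the total variation distance by $Ck\ell^{-c}$. For $b\le\beta_c$, the first bound shows that the ports lie in distinct clusters with probability at least $1-Ck\ell^{-c}$. This proves the assertion with $m=0$.

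Now let $I\subset(\beta_c,\infty)$. All the crossing events below are increasing, so the constants obtained for $b=\min I$ serve for all $b\in I$.

\smallskip
{\bf1.} \emph{Crossings.} Let $Q$ be a rectangle with sides between $w$ and $w'$ whose $w$-neighborhood lies in $R$. Conditionally on any configuration outside this neighborhood,
\begin{equation}\label{cross}
\phi(Q\text{ has open crossings in both directions})\ge1-Cw'e^{-cw}.
\end{equation}
Indeed, otherwise a dual-open path crosses $Q$. It has at most $Cw'$ possible starting points. The dual model is subcritical, and we apply the second bound in a box of radius about $w/2$ around each of them.

\smallskip
{\bf2.} \emph{Ladders.} Near a side of $R$, use coordinates in which this side lies on the horizontal axis and $R$ lies above it. Let $a$ be a point of this side, and let $w_0\le w_1$ be powers of two. We say that the \emph{ladder at $a$ from $w_0$ to $w_1$ is open} if, for each power of two $w\in[w_0,w_1]$,
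\begin{align*}
a+[-w,w]\times[w,4w]&\quad\text{is crossed vertically},\\
a+[-2w,2w]\times[2w,4w]&\quad\text{is crossed horizontally}.
\end{align*}
The horizontal crossing at scale $w$ meets the vertical crossings at scales $w$ and $2w$. Hence all these crossings lie in one cluster.

Suppose that $a+[-3w_1,3w_1]\times[0,5w_1]$ lies in $R$, and condition on the edges outside it. By \eqref{cross}, the ladder is open with probability at least $1-Ce^{-cw_0}$. Take for $w_0$ a large constant, and require in addition that all edges of $a+[-w_0,w_0]\times[0,4w_0]$ be open. By FKG and finite energy, the point $a$ itself is then joined to an open ladder with probability at least some $c_0>0$, independent of $w_1$.

\smallskip
{\bf3.} \emph{Arches.} Put a boundary point $x$ at the origin, and let $B_\rho=[-\rho,\rho]\times[0,\rho]\subset R$. A \emph{$\rho$-arch} is a simple open path in $B_\rho\setminus B_{\sqrt\rho}$ from the negative to the positive horizontal half-axis that meets the axis only at its ends.

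For a large power of four $w$, join the points $(\pm8w,0)$ to open ladders ending at scale $w$. Require vertical crossings of $[7w,9w]\times[2w,12w]$ and of its mirror image, and a horizontal crossing of $[-9w,9w]\times[10w,12w]$. This connects the two half-axes inside $B_{13w}\setminus B_{4w}$. By Steps 1 and 2 and FKG, the probability of doing so is bounded below by a positive constant, whatever the configuration outside this half-annulus. These half-annuli are disjoint, and for large $\rho$ at least $c\log\rho$ of them lie in $B_\rho\setminus B_{\sqrt\rho}$. Hence
\begin{equation}\label{arch}
\phi(\text{there is a $\rho$-arch})\ge1-C\rho^{-c}.
\end{equation}

\smallskip
{\bf4.} \emph{The function $m$.} Consider $B_\rho$ with its left, top and right sides wired together and its bottom free. Let $m_\rho$ be the probability that $x$ is connected to the wired part. This number is less than $1$, is continuous and nondecreasing in $b$, and is nonincreasing in $\rho$. Put $m=\lim m_\rho$. By Step~2, $m\ge c_0$.

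The event that a given path is the outermost $\rho$-arch depends only on the edges on and outside that path. Conditionally on these edges, the measure inside is wired on the arch and free on the bottom. By monotonicity in the domain,
\begin{equation}\label{inside}
m_\rho\le\phi(x\text{ is joined to the outermost arch}\mid\text{these edges})\le m_{\sqrt\rho}.
\end{equation}
Let $w_0$ be the largest power of two not exceeding $\sqrt\rho/4$. The cluster of an open ladder at $x$ from $w_0$ to $w_1\ge\rho$ meets every $\rho$-arch. Given $N\ge\rho$, apply this with $w_1\ge N$ in a sufficiently large rectangle. By \eqref{arch} and \eqref{inside},
$$
m_N\ge\phi(x\text{ is joined to the exterior of }B_N)\ge m_\rho-C\rho^{-c}.
$$
Thus $0\le m_\rho-m\le C\rho^{-c}$ uniformly on $I$. In particular, $m$ is continuous on $(\beta_c,\infty)$.

\smallskip
{\bf5.} \emph{Several ports.} Take $\rho=\ell^{1/3}$, so that the half-boxes $B_\rho$ around the ports are disjoint. Let $w_0$ be as in Step~4, and let $w_1$ be the largest power of two not exceeding $\sqrt\ell/10$. For each side of $R$, consider the rectangle of points at distance between $2w_1$ and $4w_1$ from this side and at least $2w_1$ from the other sides.

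With probability at least $1-Ck\ell^{-c}$, these four rectangles are crossed lengthwise, and every port has both a $\rho$-arch and an open ladder from $w_0$ to $w_1$. The four crossings form a connected set which meets every ladder. Hence, on this event, all the arches belong to one cluster.

Put $\eta_x=1$ if the port $x$ is joined to its outermost arch, and $\eta_x=0$ otherwise. Given the outermost arches and the edges outside them, the $\eta_x$ are independent. By Step~4, their law is within $Ck\ell^{-c}$ of that of independent Bernoulli variables with mean $m$. On the event above, the ports with $\eta_x=1$ share one cluster. Each of the other ports has a cluster confined under its own arch. Assigning signs to the clusters, we obtain $\nu$ up to an error $Ck\ell^{-c}$.
\end{proof}

\subsection{Networks and their realization on the lattice}

Divide $\Z$ into $\{0\}$, the intervals $[2^i,2^{i+1})$, $i\ge0$, and their reflections. Products of two such intervals will be called \emph{cells}. The cell $[2^i,2^{i+1})\times[2^j,2^{j+1})$ has index $(i,j)$ and is said to lie in column $i$.

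\begin{definition}
A network is a subgraph of the square grid of indices, with an integer $k_e$ on each edge $e$ and two integers $g_\alpha,g'_\alpha\ge0$ at each vertex $\alpha$. The load of $\alpha$ is $g_\alpha+g_\alpha'+\sum_{e\ni\alpha}|k_e|$. The network is admissible if each of its vertices $(i,j)$ has $i\ge i_0$, $|i-j|\le\sqrt i$, and load at most $\sqrt i$. Here $i_0$ is a large absolute constant.
\end{definition}

An admissible network defines a Hamiltonian \eqref{ham}. Start with $J=1$ inside the cells, $J=0$ between different cells, and $h=0$. For each edge $e$, choose $|k_e|$ bonds between the two corresponding cells and set $J=\sgn k_e$ on them. For each vertex $\alpha$, set $h=1$ at $g_\alpha$ even and $g_\alpha'$ odd boundary sites of its cell; the parity of a site is that of the sum of its coordinates.

For large $i_0$ there is room to make these choices so that, in each cell, all the selected sites and endpoints are distinct and form a set of ports, with $\ell$ the shorter side of the cell. The resulting model differs from the ferromagnet only along cell boundaries, hence at $O(n\log n)$ sites of any $n\times n$ square.

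From now on $b=|\beta|$ and $m=m(b)$. If $\beta<0$, we reverse the spins at all even sites. In both cases the model then has inverse temperature $b$ and the same couplings. Its fields are $1$ at the selected even sites and $\sgn\beta$ at the selected odd sites.

In a partition function, let us sum out all spins of a cell except its ports, and replace the resulting distribution by $\nu$. By Proposition~\ref{block}, the relative errors made in all cells of columns $i\ge t$ add up to at most
\begin{equation}\label{err}
\epsilon_I(t)=\sum_{i\ge t}(2\sqrt i+1)\,C^{\sqrt i}\,2^{-c(i-\sqrt i)},\qquad b\in I.
\end{equation}
This tends to zero as $t\to\infty$, and \emph{it does not depend on the admissible network}.

The formula for $\nu$ gives each cell $\alpha$ a spin $s_\alpha=\pm1$. Summation over the two ends of a bond between cells $\alpha$ and $\alpha'$ gives the factor $\cosh b\,(1+Jm^2s_\alpha s_{\alpha'}\tanh b)$. Summation over a port with field $\pm1$ gives $\cosh b\,(1\pm ms_\alpha\tanh b)$. Define $K$ and $L$ by
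$$
\tanh K=m^2\tanh b,\qquad\tanh L=m\tanh b.
$$
Up to a factor depending only on $\beta$, the cell spins thus have the weight
\begin{equation}\label{ideal}
\exp\Big(K\sum_{e=\alpha\alpha'}k_es_\alpha s_{\alpha'}+L\sum_\alpha(g_\alpha+g_\alpha'\sgn\beta)s_\alpha\Big).
\end{equation}
Partition functions computed with \eqref{ideal} will be called \emph{ideal}. On the set
$$
T=\{\beta:|\beta|>\beta_c\}
$$
the functions $K$ and $L$ are positive and continuous, and $K$ is strictly increasing in $b$.

\subsection{Approximation of arbitrary weights}

For $q\ge1$, the $q$th \emph{wire} is the staircase path through the indices
$$
\dots,\ (i,i+2q-1),\ (i,i+2q),\ (i+1,i+2q),\ \dots.
$$
Different wires are disjoint. The two edges displayed get the coupling $\kappa_i=\lfloor\sqrt i/2\rfloor$, and wires carry no fields.

A \emph{junction of type $(r,r')$} is a finite network in columns $i_1\le i\le i_2$ that contains the \emph{entrances} $(i_1,i_1+2q-1)$, $q\le r$, and the \emph{exits} $(i_2,i_2+2q)$, $q\le r'$. One can attach $r$ wires to it on the left and $r'$ on the right. After a sufficiently long shift along the diagonal, its vertices satisfy the conditions of admissibility, even with the wires attached.

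For positive functions of $\beta$ and of some spins, we write $F\approx_\epsilon G$ if $|\log(F/G)-c(\beta)|\le\epsilon$ for some function $c$ of $\beta$ alone.

\begin{lemma}\label{junction}
Let $I\subset T$ be compact and let $\epsilon>0$. For $u\in\{\pm1\}^r$ and $v\in\{\pm1\}^{r'}$, let $W_\beta(u,v)>0$ be continuous in $\beta\in I$. Then there is a junction whose ideal partition function $\widetilde W_\beta(u,v)$, with entrance spins $u$ and exit spins $v$, satisfies $\widetilde W\approx_\epsilon W$ on $I$.
\end{lemma}

\begin{proof}
Put $z=e^{2K}$ and $\tau=\sgn\beta$. For fixed $\tau,u,v$, the number $W$ is a positive continuous function of $z/(1+z)$ on a compact subset of $(0,1)$. Extend it to a positive continuous function on $[0,1]$, take a Bernstein polynomial, and approximate its coefficients by rationals. We obtain a degree $d$ and positive integers $c_a(\tau,u,v)$ such that
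\begin{equation}\label{poly}
\sum_{a=0}^dc_a(\tau,u,v)z^a\approx_{\epsilon/2}W_\beta(u,v).
\end{equation}

Take a Boolean circuit of AND and NOT gates, with $+1$ standing for truth. Its inputs are $\tau,u,v$, a string $w\in\{\pm1\}^d$, and a string $y$ having at least $\max c_a$ possible values. It accepts if and only if, for some $a$, the string $w$ consists of $a$ pluses followed by minuses and $y$ is among the first $c_a(\tau,u,v)$ strings. The left side of \eqref{poly} is then the sum of $z^{\#\{j:\,w_j=1\}}$ over the accepted pairs $(w,y)$.

Draw the circuit in a vertical strip, with $u$ on the left edge and $v$ on the right edge, both in their natural order. Replace each crossing by a planar circuit that interchanges two bits \cite{M}. Give each input and each terminal of each gate its own spin. Impose the constraints by the following penalties:
$$
\begin{array}{ll}
s'=s:&1-ss',\\
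s'=\text{NOT }s:&1+ss',\\
s''=s\text{ AND }s':&3-s-s'+2s''+ss'-2ss''-2s's'',\\
\text{the output $s$ is true}:&1-s.
\end{array}
$$
Each penalty is zero when its constraint holds and is a positive integer otherwise. An AND gate is a small triangle, so the interaction graph is planar.

Replace each linear term $s$ by $ss^*$, where $s^*$ is a new pendant spin. Attach a new pendant spin also to each $w_j$, by an edge that we call \emph{special}. We will pin all these pendant spins to $+1$, and the input $\tau$ to $\sgn\beta$.

Approximate the drawing in a fine square grid. Each vertex becomes a tree, these trees are disjoint, and each edge becomes a grid edge between two trees. Widening the strip, extend the trees of $u$ and $v$ by disjoint paths to the prescribed entrances and exits. Put the penalty $1-ss'$ on all tree edges, and let $\cal E$ be the total penalty.

For a large integer $N$, choose the couplings so that the first sum in \eqref{ideal} is, up to a constant, $-N{\cal E}$ plus the terms of the special edges, which get coupling $1$. Pin the pendant spins by $g=N^2$ and the input $\tau$ by $g'=N^2$.

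Since $K$ and $L$ are bounded above and away from zero on $I$, we can normalize the weights as follows. A configuration violating a pin has weight at most $e^{CN-cN^2}$. If all pins are respected, then ${\cal E}\ge0$ and the weight is $e^{-NK{\cal E}}z^{\#\{j:\,w_j=1\}}$. Among the latter configurations with given $u$ and $v$, those with ${\cal E}=0$ correspond bijectively to the accepted pairs $(w,y)$. Hence the normalized partition function converges, uniformly on $I$, to the left side of \eqref{poly} as $N\to\infty$.
\end{proof}

\section{Realization of simplex bundles}

\subsection{Planar Ising models}

\begin{theorem}\label{main}
Let $S$ be a proper simplex bundle whose fibers are nonempty and are single points for $|\beta|\le\beta_c$. Then $S$ is isomorphic to the Gibbs bundle of a nearest-neighbor Ising model on $\Z^2$ with $J_{xy}\in\{-1,0,1\}$ and $h_x\in\{0,1\}$, which coincides with the ferromagnet outside a set of density zero.
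\end{theorem}

\begin{proof}
By Proposition~\ref{pres}, we may assume that $S=\varprojlim P_n$, where $n\ge1$, $V_n=\{\pm1\}^{r_n}$, and the kernels are positive. We build an admissible network in which wires alternate with junctions. There will be columns $t_1<t_2<\dots$ such that only the first $r_n$ wires pass from column $t_n-1$ to column $t_n$.

\smallskip
{\bf1.} \emph{The Gibbs bundle as a projective limit.} Put
$$
\Lambda_n=\{x\in\Z^2:|x_1|<2^{t_n},\ |x_2|<4^{t_n}\}.
$$
These sets are unions of cells and increase to $\Z^2$. The only nonzero bonds leaving $\Lambda_n$ are those of the $r_n$ wires. Let $X_n\subset\Lambda_{n+1}\setminus\Lambda_n$ be the set of their outer endpoints, let $q(x)$ be the wire of $x\in X_n$, and put $\Omega_n=\{\pm1\}^{X_n}$.

Let $Z_n(\xi)$ be the partition function of $\Lambda_n$ with boundary condition $\xi\in\Omega_n$. Let $Y_n(\xi,\xi')$ be that of $\Lambda_{n+1}\setminus\Lambda_n$, without the bonds to $\Lambda_n$, with the spins on $X_n$ fixed to $\xi$ and with boundary condition $\xi'\in\Omega_{n+1}$. The conditional distribution on $X_n$, given the spins outside $\Lambda_{n+1}$, is the kernel
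\begin{equation}\label{Q}
Q_n(\xi',\xi)=\frac{Z_n(\xi)Y_n(\xi,\xi')}{Z_{n+1}(\xi')},\qquad Z_{n+1}(\xi')=\sum_\xi Z_n(\xi)Y_n(\xi,\xi').
\end{equation}
The marginals of a Gibbs measure on the sets $X_n$ form a point of $\varprojlim Q_n$. Conversely, such a point gives, by averaging over boundary conditions, consistent measures on the $\Lambda_n$, and these define a Gibbs measure. Both maps are continuous and fiberwise affine. So the Gibbs bundle is $\varprojlim Q_n$. This is the usual description of measures with given cotransition probabilities; compare \cite[Proposition~1]{V}.

For $u,v\in V_n$ and $\xi\in\Omega_n$, put
$$
a_n(u,\xi)=\prod_{x\in X_n}\frac{1+mu_{q(x)}\xi_x}2,\qquad
d_n(v,\xi)=\prod_{x\in X_n}(1+mv_{q(x)}\xi_x\tanh b),
$$
and let $\widehat Z_n(u)=\sum_\xi Z_n(\xi)a_n(u,\xi)$. Define kernels in the two directions between $V_n$ and $\Omega_n$:
$$
E_n(u,\xi)=\frac{Z_n(\xi)a_n(u,\xi)}{\widehat Z_n(u)},\qquad
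D_n(\xi,v)=\frac{d_n(v,\xi)}{\sum_{v'}d_n(v',\xi)}.
$$
All these functions are positive and continuous on $T$. They depend only on the model in $\Lambda_n$ and on the bonds leaving it.

\smallskip
{\bf2.} \emph{The inductive construction.} Let $I_n=\{\beta:\beta_c+1/n\le|\beta|\le\beta_c+n\}$. Below, $\approx$ means $\approx_\epsilon$ on $I_n$ with $\epsilon=O(2^{-n})$, the implied constant being absolute.

At the beginning of step $n$, the network is fixed to the left of some column $t_n^0$, and from there on it is provisionally continued by $r_n$ wires. For $n=1$ we just start $r_1$ wires in a sufficiently distant column. We are going to choose $t_n>t_n^0$ and then realize the weight
\begin{equation}\label{W}
W(u,v)=\frac{P_n(v,u)}{\widehat Z_n(u)}.
\end{equation}
The denominator compensates for everything built earlier, including its errors.

Although $W$ depends on $t_n$, it has a bound that does not. The part of a wire in columns $i\ge t_n^0$ carries no fields and is attached to the rest by at most $\kappa_{t_n^0}$ bonds. Reversing all its spins, together with the corresponding coordinate of $u$, shows that
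$$
\widehat Z_n(u)/\widehat Z_n(u')\le\exp(2b\,r_n\kappa_{t_n^0}).
$$
Hence $\max W/\min W\le C_n$ at every $\beta\in I_n$, with $C_n\ge1$ independent of $t_n$. Choose $t_n$ so large that, for $\beta\in I_n$, the error \eqref{err} with $t=t_n$ is at most $4^{-n}$, and
\begin{equation}\label{wires}
C_n(r_n+r_{n+1})\sum_{i\ge t_n}e^{-2K\kappa_i}\le4^{-n}.
\end{equation}

Now $W$ is fixed. Lemma~\ref{junction} gives a junction of type $(r_n,r_{n+1})$ with $\widetilde W\approx W$. Shift it along the diagonal beyond column $t_n$, far enough for admissibility. End the $r_n$ wires at its entrances, and start $r_{n+1}$ wires at its exits. Let $t_{n+1}^0$ be the first column after the junction. This completes step $n$.

\smallskip
{\bf3.} \emph{Comparison of the kernels.} Let $M_n(u,v)$ be the ideal partition function of the network in columns $t_n\le i<t_{n+1}$. Here $u$ gives the spins of the first cells of the incoming wires, and $v$ those of the last cells of the outgoing wires.

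The transfer matrix of a wire edge with coupling $\kappa_i$ is proportional to a symmetric stochastic matrix that changes the spin with probability at most $e^{-2K\kappa_i}$. Hence $M_n$ is proportional to $F\widetilde WF'$, where $F$ and $F'$ are symmetric stochastic matrices. By \eqref{wires}, their diagonal entries are at least $1-2\cdot4^{-n}/C_n$. Since $\max\widetilde W/\min\widetilde W=O(C_n)$, it follows that $M_n\approx W$.

Apply Proposition~\ref{block} to all cells of the network in these columns, and sum over their ports outside $X_n$, as in Section~3.2. This gives
\begin{equation}\label{Y}
Y_n(\xi,\xi')\approx\sum_{u,v}a_n(u,\xi)M_n(u,v)d_{n+1}(v,\xi').
\end{equation}
Multiplying by $Z_n(\xi)$ and using \eqref{W}, we obtain
$$
Z_n(\xi)Y_n(\xi,\xi')\approx\sum_vd_{n+1}(v,\xi')\,(P_nE_n)(v,\xi).
$$
Summation over $\xi$ yields
\begin{equation}\label{Z}
Z_{n+1}(\xi')\approx\sum_vd_{n+1}(v,\xi').
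\end{equation}
The last two relations hold with the same factor depending on $\beta$. Dividing them, we see from \eqref{Q} that
\begin{equation}\label{first}
\|Q_n-D_{n+1}P_nE_n\|=O(2^{-n})\quad\text{on }I_n.
\end{equation}

Next, put $\kappa=\kappa_{t_{n+1}-1}$. By \eqref{Z}, for $u,v\in V_{n+1}$,
\begin{align*}
\widehat Z_{n+1}(u)\,(E_{n+1}D_{n+1})(u,v)&\approx\sum_\xi a_{n+1}(u,\xi)d_{n+1}(v,\xi)\\
&=\prod_{q=1}^{r_{n+1}}(1+u_qv_q\tanh K)^\kappa.
\end{align*}
Each coordinate in which $v$ differs from $u$ reduces this product by the factor $e^{-2K\kappa}$. Thus the off-diagonal mass in each row of $E_{n+1}D_{n+1}$ is $O\big((1+e^{-2K\kappa})^{r_{n+1}}-1\big)$. By \eqref{wires},
\begin{equation}\label{second}
\|E_{n+1}D_{n+1}-\mathrm{Id}\|=O(2^{-n})\quad\text{on }I_n.
\end{equation}

Every compact subset of $T$ lies in all but finitely many $I_n$. Therefore, over $T$,
$$
\varprojlim Q_n\ \cong\ \varprojlim D_{n+1}P_nE_n\ \cong\ \varprojlim E_{n+1}D_{n+1}P_n\ \cong\ \varprojlim P_n.
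$$
The first and last isomorphisms follow from Lemma~\ref{pert}, \eqref{first} and \eqref{second}. The two middle systems are obtained by keeping alternate levels of the single system
$$
\cdots\longrightarrow\Omega_{n+1}\xrightarrow{\,D_{n+1}P_n\,}V_n\xrightarrow{\,E_n\,}\Omega_n\longrightarrow\cdots,
$$
so they have the same limit.

\smallskip
{\bf4.} \emph{High temperatures.} Let $|\beta|\le\beta_c$. By Proposition~\ref{block} and \eqref{err}, formula \eqref{Y} holds with $m=0$ and with an error tending to zero. Its right side is now independent of $\xi$ and $\xi'$. By \eqref{Q}, the largest distance between two rows of $Q_n$ tends to zero. So any two points of the fiber satisfy $\|\mu_n-\mu'_n\|\to0$, and hence they coincide.

Both bundles thus have one-point fibers over $[-\beta_c,\beta_c]$, and the isomorphism over $T$ extends to a bijection over $\R$. In a proper bundle, a sequence whose projections converge to a point with a one-point fiber must converge to that fiber. Hence the bijection and its inverse are continuous everywhere.
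\end{proof}

\subsection{General classical and quantum systems}

We can now answer Problem~1.

\begin{theorem}\label{class}
Let $d\ge2$. For a proper simplex bundle $S$, the following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $S$ is isomorphic to the Gibbs bundle of a classical finite-range system on $\Z^d$;
\item[\rm(ii)] $S$ is isomorphic to the KMS bundle of a quantum finite-range system on $\Z^d$;
\item[\rm(iii)] all fibers of $S$ are nonempty, and those over some neighborhood of $0$ are single points.
\end{itemize}
\end{theorem}

\begin{proof}
A finite-range system has an equilibrium state for every real $\beta$, and only one for small $|\beta|$. For classical systems see \cite[Chapters~4 and~8]{G}, and for quantum systems see \cite[Section~6.2]{BR}. So each of (i) and (ii) implies (iii).

Suppose that (iii) holds, with one-point fibers for $|\beta|\le\beta_0$. Apply Theorem~\ref{main} to $S$ with the projection $(\beta_c/\beta_0)\pi$, and multiply the resulting Hamiltonian by $\beta_c/\beta_0$. If $d>2$, place this model in a coordinate plane and leave the other spins without interaction. This proves (i).

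Regard the same Hamiltonian as a diagonal interaction on $\bigotimes_{x}M_2(\mathbb C)$. Its flow fixes the diagonal subalgebra. A KMS state $\omega$ therefore satisfies $\omega(fa)=\omega(af)$ for all diagonal $f$, so it vanishes on off-diagonal matrix units and is determined by a measure $\mu$ on spin configurations. For a state of this form, the KMS condition on local matrix units says exactly that the conditional probabilities under $\mu$ of two configurations in a finite volume have the ratio of their Boltzmann weights. Thus restriction to the diagonal identifies the KMS bundle with the Gibbs bundle, and (ii) follows.
\end{proof}

\section{Comments and examples}

\subsection{Two examples}

The models in the following corollaries are of the kind described in Theorem~\ref{main}.

\begin{corollary}
There is one Ising model on $\Z^2$ such that, for every metrizable Choquet simplex $\Sigma$, the values of $\beta$ for which ${\cal G}_\beta$ is affinely homeomorphic to $\Sigma$ are dense in $(\beta_c,\infty)$.
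\end{corollary}

\begin{proof}
Let ${\cal K}_n$ be the polytope of kernels from $\{1,\dots,n+1\}$ to $\{1,\dots,n\}$. Take a continuous $1$-periodic surjection $\gamma_n\colon\R\to{\cal K}_n$, and put $P_n(\beta)=\gamma_n(N_n\beta)$. Choose $N_{n+1}\ge2N_n$ so large that $P_n$ varies by at most $2^{-n}$ on intervals of length $2/N_{n+1}$.

By \cite{LL}, after repeating and padding levels, $\Sigma$ is the limit of some kernels $Q_n\in{\cal K}_n$. Start from any real number $\beta_k$, with $k$ large. For $n>k$, choose $\beta_n$ within $1/N_n$ of $\beta_{n-1}$ so that $P_n(\beta_n)=Q_n$. The limit $\beta$ is within $2/N_{n+1}$ of $\beta_n$ for every $n\ge k$. Hence $\|P_n(\beta)-Q_n\|\le2^{-n}$ for $n>k$, and by Lemma~\ref{pert} the fiber over $\beta$ is $\Sigma$. Such values of $\beta$ are therefore dense.

Finally, mix $P_n(\beta)$ with the uniform kernel, giving $P_n(\beta)$ the weight $\min(1,n(\beta-\beta_c)_+)$. The fibers over $\beta\le\beta_c$ become points. At each $\beta>\beta_c$ only finitely many kernels change, so the fiber stays the same. Now apply Theorem~\ref{main}.
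\end{proof}

In particular, at a dense set of low temperatures ${\cal G}_\beta$ is the Poulsen simplex, so that the pure phases are dense among all Gibbs measures. At another dense set of low temperatures the Gibbs measure is unique.

For any model, the set of $\beta$ at which phases coexist is an $F_\sigma$ set, because the diameter of ${\cal G}_\beta$ is upper semicontinuous. Below the critical temperature there is no other restriction.

\begin{corollary}
For every $F_\sigma$ set $F\subset(\beta_c,\infty)$, there is an Ising model on $\Z^2$ with exactly two pure phases for $\beta\in F$ and a unique Gibbs measure for all other $\beta$.
\end{corollary}

\begin{proof}
We may assume that $F$ is an increasing union of nonempty compact sets $F_k$. Write the indicator of each open set $\R\setminus F_k$ as the sum of a series of continuous functions with values in $[0,1]$. Enumerate the terms of all these series as $g_1,g_2,\dots$. Then $\sum_ng_n(\beta)=\#\{k:\beta\notin F_k\}$, which is finite exactly when $\beta\in F$.

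On a two-point set, let $P_n=(1-g_n)\mathrm{Id}+g_nU$, where $U$ is the uniform kernel. For $\beta\in F$ the fiber of the limit is a segment, by Lemma~\ref{pert}. For other $\beta$ we have $\prod_{n\ge k}(1-g_n(\beta))=0$ for every $k$, and the fiber is a point. Apply Theorem~\ref{main}.
\end{proof}

For instance, phases may coexist precisely at the rational values of $\beta>\beta_c$.

\subsection{The role of translation invariance}

Our models differ from the ferromagnet on a set of density zero, so they all have its free energy. Thus the free energy gives no information about the simplices ${\cal G}_\beta$ for $\beta>\beta_c$.

The construction depends on cells of increasing size, and Theorem~\ref{class} does not determine which bundles come from translation invariant interactions. That question remains open, as does the following special case.

\begin{problem}
Can the simplex of all Gibbs measures of a translation invariant finite-range system be the Poulsen simplex?
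\end{problem}

\end{document}
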